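\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem*{IS}{Theorem (Inou--Shishikura)}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\def\C{\mathbb C}\def\R{\mathbb R}\def\Z{\mathbb Z}\def\N{\mathbb N}
\def\a{\alpha}\def\e{\varepsilon}\def\z{\zeta}
\def\area{\operatorname{area}}\def\Exp{\operatorname{Exp}}
\def\re{\operatorname{Re}}\def\im{\operatorname{Im}}
\def\T{\mathrm T}\def\Trap{\mathcal T}\def\Col{\mathcal C}\def\Pet{\mathcal P}

\begin{document}

\title{The arithmetic threshold for quadratic Julia sets with positive area}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how slowly the continued fraction of a number $\a$ of high type can grow if the Julia set of $e^{2i\pi\a}z+z^2$ has positive area. The answer is the convergence of a series involving the iterated logarithm. For an explicit class of rotation numbers, we obtain a necessary and sufficient condition for positive area.
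\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $\a=[0,a_1,a_2,\ldots]$ be irrational, with approximants $p_n/q_n$, and let $J_\a$ be the Julia set of $P_\a(z)=e^{2i\pi\a}z+z^2$. The area of $J_\a$ depends on the growth of the $a_n$.
\begin{itemize}
\item It is zero if $(a_n)$ is bounded \cite{P}, and more generally if $\log a_n=O(\sqrt n)$ \cite{PZ}.
\item Buff and Ch\'eritat \cite{BC} showed that it can be positive, with a Cremer point or with a Siegel disk. They insert, at non-explicit places of a bounded sequence, entries $a_{n+1}$ which are exponentially large in $q_n$.
\item Qiao and Qu \cite{QQ} gave sufficient arithmetic conditions for positive area in both cases.
\end{itemize}
As far as we know, no condition was known to be necessary and sufficient on a class where both behaviors occur. We locate the transition.

A number is of \emph{high type} if $a_n\ge N$ for all $n$, where $N$ is a large universal constant. The examples of \cite{BC} are of this kind. Set
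\[\T(0)=1,\qquad \T(k+1)=e^{\T(k)},\qquad \log^*x=\min\{k~;~\T(k)\ge x\}.\]

\begin{theorem}\label{t1}
For every $M\ge N$ and every sufficiently large $L$, the following holds. Assume that $\a$ is of high type, that $a_n\le M$ when $L\nmid n$, and that $A_j:=a_{jL}$ is nondecreasing.
\begin{enumerate}
\item If $\sum_j2^{-\log^*A_j}<\infty$, then $J_\a$ has positive area.
\item If this series diverges and $A_{j+1}\le e^{A_j}$ for large $j$, then $J_\a$ has zero area.
\end{enumerate}
\end{theorem}

For example, let $\theta>0$ and $A_j=\T(\lceil\theta\log_2j\rceil)$ for large $j$. Then $P_\a$ has a Siegel disk, and $J_\a$ has positive area if and only if $\theta>1$. The choice $A_j=\T(2j)$ gives a Cremer point and positive area. So theorem \ref{t1} contains theorems 1 and 2 of \cite{BC}.

The second result gives the optimal growth among all numbers of high type.

\begin{theorem}\label{t2}
Let $\psi$ be an increasing function with $x^2\le\psi(x)\le e^{\sqrt x}$ for $x\ge x_0>1$. There is an $\a$ of high type such that $q_{n+1}\le\psi(q_n)$ for large $n$ and $\area(J_\a)>0$ if and only if
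\[\sum_j2^{-\log^*\psi^{\circ j}(x_0)}<\infty .\]
\end{theorem}

The series converges as soon as some iterate of $\psi$ dominates the exponential. So an arbitrarily small fractional iterate of $\exp$ is enough growth for positive area. The series diverges for $\psi(x)=\exp^{\circ k}(C\log^{\circ k}x)$, whatever $k\ge1$ and $C\ge2$.

We do not treat numbers which are not of high type. Also, our proof of positivity needs the blocks of bounded entries, so it does not decide the conjecture that every quadratic Cremer Julia set has positive area \cite{QQ}.

The proofs draw on
\begin{itemize}
\item the renormalization of Inou and Shishikura \cite{IS}, in the form given in \cite{BC}, and estimates on Fatou coordinates like those of Cheraghi \cite{Ch};
\item Yoccoz's method of following heights through a renormalization tower \cite{Y};
\item the observation in \cite[\S1.4]{BC} that half of a Siegel disk survives the insertion of a large entry, which explains the number $2$ in our series;
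\item the probabilistic approach of Avila and Lyubich to Feigenbaum Julia sets \cite{AL1,AL2}.
\end{itemize}
We do not construct $\a$ by successive perturbations. We fix it and count how often orbits move between levels of the tower.

\section{The convergent case}

Throughout, $\a$ is of high type, $P=P_\a$, and $\Delta$ is the Siegel disk of $P$, empty if there is none. We set
\[b_n=[a_{n+1},a_{n+2},\ldots],\qquad B_n=\sum_{m\ge n}\frac{\log b_m}{b_n\cdots b_{m-1}} .\]

\subsection{Strategy of the proof}

We will attach two numbers to each level $n$ of the tower. The first one, $\Gamma_n>0$, measures how often orbits leave that level. The second one, $\beta_n$, is the area of the set of points which enter $\Delta$ at level $n$ or deeper. The sequence $(\beta_n)$ is finite and nonincreasing.

\begin{proposition}\label{key}
Let $\a$ be as in theorem \ref{t1}, with $A_j\to\infty$. If $\area(J_\a)=0$, there is a constant $C'$ such that for all large $j$,
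\begin{enumerate}
\item[(i)] $\Gamma_n\le C'\beta_{jL}$ for all $n\ge jL$, and
\item[(ii)] $\displaystyle\beta_{jL}\le C'\sum_{n\ge jL}2^{-\log^*A_{\lfloor n/L\rfloor}}(\Gamma_n+\beta_n)$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of theorem \ref{t1}(1) assuming proposition \ref{key}]
Suppose $\area(J_\a)=0$. For large $j$,
\[\beta_{jL}\le C'(C'+1)L\,\beta_{jL}\sum_{i\ge j}2^{-\log^*A_i}.\]
The last sum tends to $0$, so $\beta_{jL}=0$ for large $j$. By (i), this contradicts $\Gamma_n>0$.
\end{proof}

Proposition \ref{key} is proved in section \ref{proof}. Except for proposition \ref{upper}, the preparation applies to every $\a$ of high type.

\subsection{The renormalization tower}

Set $v=-4/27$ and $\Exp(\z)=v\,\overline{e^{2i\pi\z}}$. The \emph{height} of $x=\Exp\z$ is $\im\z$, and we say that $\z$ is \emph{above} $x$. Let $\Pi(z)=z(1+z)^2$. Let $U$ be the set $\Pi^{-1}\bigl(D(0,|v|e^{4\pi})\bigr)$, minus $\left]-\infty,-1\right]$ and the component of $\Pi^{-1}\bigl(\overline D(0,|v|e^{-4\pi})\bigr)$ containing $-1$. The nonzero values of $\Pi|_U$ have height $>-2$. A point of height $\ge2$ has exactly one preimage in $U$. A point other than $v$ with height in $\left]-2,2\right[$ has at least two.

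We use the following results of \cite{IS}, as presented in \cite[\S1.5]{BC}.

\begin{IS}
There are constants $R$, $k\ge2$ and a Jordan domain $U^0\Subset U$ such that the following holds if $N$ is large. There are maps $f_0=P$ and $f_n=\Pi\circ\varphi_n^{-1}$ for $n\ge1$, with $\varphi_n:U\to U_n$ conformal, $\varphi_n(0)=0$ and $f_n'(0)=e^{2i\pi/b_n}$, such that:
\begin{itemize}
\item there are a petal $\Pet_n\not\ni0$ and an isomorphism $\Phi_n:\Pet_n\to\{0<\re\z<b_n-R\}$ which conjugates $f_n$ to $\z\mapsto\z+1$ and sends the critical value to $1$; the upper end of the strip corresponds to $0$ and the lower end to another fixed point $\sigma_n$;
\item there is a set $D_n\subset\Pet_n$, mapped by $\Exp\circ\,\Phi_n$ onto $U_{n+1}\setminus\{0\}$ and by $f_n^{k}$ into $\{\re\Phi_n<2\}$, on which $\Exp\circ\,\Phi_n\circ f_n^k=f_{n+1}\circ\Exp\circ\,\Phi_n$;
\item for $n\ge1$, the sets $\Pet_n$ and $f_n^i(D_n)$, $0\le i\le k$, lie in $\varphi_n(U^0)$;
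\item the critical orbit of each $f_n$ is infinite.
\end{itemize}
The maps $\varphi_n$ and $\Phi_n^{-1}$ range in compact families of univalent maps.
\end{IS}

Distances and areas in the plane of $f_n$, $n\ge1$, are measured in the cylinder $\C/\Z$ through $\Exp$. Univalent maps may be antiholomorphic.

Fix smooth Jordan domains $U^0\Subset U^1\Subset U^2\Subset U$ and put $U_n^i=\varphi_n(U^i)$. Let $F_n$ be the lift of $f_n$ by $\Exp$ which is closest to the identity near $+i\infty$. By compactness, $F_n-\mathrm{id}$ is uniformly bounded above $U_n^2$. By Koebe's theorem, for $y=\im\z>2$,
\begin{equation}\label{near}
|F_n^{-1}(\z)-\z|\le C\,(1/b_n+e^{-2\pi y}),\qquad |(F_n^{-1})'(\z)-1|\le Ce^{-2\pi y}.
\end{equation}

We choose large constants in the order $R_1$, $R_0$, $N$, $H$. The first three are universal, and $H$ can be increased at will. The letters $c,C$ denote universal constants. The symbols $\lesssim$, $\gtrsim$, $\asymp$ hide constants which depend only on $H$. Set
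\[\Sigma'=\{|\re\z-R_0|<R_1\},\qquad\Sigma=\{|\re\z-R_0|<2R_1\}.\]
We check in the appendix that $\Phi_n^{-1}(\Sigma)$ avoids the ray $i\sigma_n\R_+$. For $n\ge1$, let $S_n=\{\kappa_n<\re\z\le\kappa_n+1\}$, where $\kappa_n\in\left[R_0,R_0+1\right[$ is such that the sides of $S_n$ are above this ray. Define
\[\Psi_0=\mathrm{id},\qquad \Theta_n=\Psi_{n-1}\circ\Phi_{n-1}^{-1}:\Sigma\to\C,\qquad \Psi_n=\Theta_n\circ(\Exp|_{S_n})^{-1}:\C^*\to\C .\]
The charts $\Theta_n$ are univalent and the sets $\Psi_n(\C^*)$ decrease. Since $\Phi_n^{-1}$ omits $0$, Koebe's $1/4$-theorem gives, for any branch $\chi_n$ of $\Exp^{-1}\circ\,\Phi_n^{-1}$,
\begin{equation}\label{contr}
|\chi_n'(\z)|\le\frac{2}{\pi\re\z}\qquad(0<\re\z<b_n/4).
\end{equation}
In particular $|\Theta_n'|\le C3^{-n}$.

\begin{definition}
An orbit of $P$ \emph{visits level $n$ in state $x$} when it passes through $\Psi_n(x)$. The visit is a \emph{step} if there is a previous visit to level $n$ and the latest one has its state in $U_n$. Otherwise it is an \emph{arrival}. An \emph{exit} is a step whose state is not in $U_n$.
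\end{definition}

Let $\z\in S_{n+1}$ be above $x\in U_{n+1}$. The $f_n$-orbit of $\Phi_n^{-1}(\z)$ runs along the petal to $D_n$ and goes to $\{\re\Phi_n<2\}$ in $k$ iterates. It then runs along the petal to the point of $\Phi_n^{-1}(S_{n+1})$ corresponding to $f_{n+1}(x)$. We call this piece of orbit a \emph{passage} of $f_n$. A point with $\re\Phi_n\le b_n/2$ stays in the petal for $k$ iterates. So $D_n\subset\{\re\Phi_n>b_n/2\}$, and:
\begin{itemize}
\item[(P)] a passage meets $\{2\le\re\Phi_n\le b_n/2\}$ only during its initial and final runs.
\end{itemize}
By induction, \emph{$f_n$ is the first return map to level $n$}, on $U_n\setminus\{0\}$. At each lower level, such a return is a concatenation of passages.

Likewise, if $\z\in\Sigma'$ is above $U_n^2$, the orbit of $\Theta_n(\z)$ reaches $\Theta_n(F_n(\z))$ after one \emph{turn} through $\Pet_{n-1}$. The duration $q$ of the turn is locally constant by the identity theorem, and is the same for $\z$ and $\z+1$. So it depends only on $n$ (compare \cite[\S1.5.5]{BC}), and
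\begin{equation}\label{turn}
P^q\circ\Theta_n=\Theta_n\circ F_n .
\end{equation}
Between two consecutive turns the orbit crosses $\Theta_n(S_n)$. Hence:
\begin{itemize}
\item[(T)] a visit which comes at the end of two consecutive turns is a step.
\end{itemize}

\begin{definition}
Let $m<m'$, and let $x'$ be a state of level $m'$ with height $\ge3$. A state $x$ of level $m$ \emph{descends} to $x'$ if $\Psi_m(x)$ lies on the orbit from $\Psi_{m'}(f_{m'}^{-1}(x'))$, excluded, to its first return $\Psi_{m'}(x')$, included.
\end{definition}

In that case $x'$ is the state of the first visit of $\Psi_m(x)$ to level $m'$. The relation is transitive. The next lemma is proved in the appendix.

\begin{lemma}\label{heights}
We have $c\le b_n|\sigma_n|\le C$. Let $x\ne\sigma_n$ be a state of level $n\ge0$ with height $y\ge H$, and set
\[d=\min(b_n,e^{2\pi y}),\qquad u(x)=\frac{b_n}{2\pi}\log\Bigl|1-\frac{\sigma_n}{x}\Bigr|.\]
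\begin{enumerate}
\item If $u(x)\ge H+C\log d$, then $x$ descends to level $n+1$ at a height $\ge H$.
\item If $x$ descends to a state $x'$ of level $n+1$ and height $y'\ge H$, then $|y'-u(x)|\le C\log d$. In the coordinates $\z$, the inverse branch $g:x'\mapsto x$ extends to a disk of radius $3$, with $|g'|\le C/d$ and $|g''/g'|\le C/y'$.
\item If $u(x)\le-2H-C\log d$, the orbit visits level $n+1$ at a height $\le-H$.
\end{enumerate}
In addition:
\begin{enumerate}
\item[(4)] after a visit at a height $y'\le-H$, there is a next visit to the same level, at a height $\le y'/2$;
\item[(5)] for some $H'\ge H+1$ depending only on $H$, a state which descends to the next level at a height $\ge H'$ has height $\ge H$.
\end{enumerate}
\end{lemma}

In particular, if $y\ge H$ and $y\ge\frac1{2\pi}\log b_n+H/2$, then $x$ descends to level $n+1$ at a height $y'\ge H$ with
\begin{equation}\label{passive}
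\Bigl|\,y'-b_n\Bigl(y-\frac{\log b_n}{2\pi}\Bigr)\Bigr|\le Cb_n .
\end{equation}

\subsection{The control of the post-critical set}

Let $\mathcal O$ be the closure of the orbit of the critical value of $P$, and let $\z_*=R_0-3i$.

\begin{lemma}\label{pc}
The critical orbit meets $\Theta_n(\Sigma)$ exactly at the points $\Theta_n(\z)$ with $\z$ above some $f_n^i(v)$, $i\ge0$. These states lie in $U_n^0$ and have height $>-2$. The lower end $\Psi_{n-1}(\sigma_{n-1})$ of the chart is not in $\mathcal O$.
\end{lemma}

\begin{proof}
Since $\Exp(1)=v$, the critical orbit of $f_{n-1}$ is an initial run followed by the passages associated with $v,f_n(v),\ldots$. The first two claims follow from (P) by induction. This orbit never spends more than $k$ consecutive iterates outside $\{\im\Phi_{n-1}>-2\}$. So it cannot accumulate at the fixed point $\sigma_{n-1}$.
\end{proof}

Any $\z\in\Sigma'$ which is not above $U_n^1$ can be joined to $\z_*$ by a path staying at a definite distance from $\Theta_n^{-1}(\mathcal O)$. Indeed, move downwards, follow $\partial U_n^1$ to its lowest point if it is met, and continue down to $\{\im\z\le-3\}$. The horizontal extent of this descent is bounded by compactness. We choose $R_1$ so that the path stays well inside $\Sigma$.

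\begin{lemma}\label{free}
Suppose the orbit of $z$ has an arrival at level $n$, at time $t$ and height $>3$. Then the branch of $P^{-t}\circ\Theta_n$ leading to $z$ is univalent on $\Omega=\{|\re\z-R_0|<5,\ \im\z>3\}$.
\end{lemma}

\begin{proof}
Otherwise, one of the pullbacks of $\Theta_n(\Omega)$ along the orbit contains the critical point. The critical orbit then follows these pullbacks to a point $\Theta_n(\z')$ with $\z'\in\Omega$. Points of height $\ge2$ differ from $v$ and have one preimage. So the critical orbit reaches $\Theta_n(\z')$ by two turns from $\Theta_n(F_n^{-2}\z')$. By \eqref{turn}, the pullback at time $t-2q$ is $\Theta_n(F_n^{-2}\Omega)$. By (T), the visit is a step, a contradiction.
\end{proof}

\begin{lemma}\label{siegel}
Set $\Delta_n=\Psi_n^{-1}(\Delta)$.
\begin{enumerate}
\item We have $\Delta_n\subset U_n$, and $f_n:\Delta_n\to\Delta_n$ is a bijection.
\item An orbit in $\Delta\setminus\{0\}$ visits every level. The heights of its visits to level $n$ tend to $+\infty$ with $n$.
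\item For a universal $C_0$, the set $\Delta_n$ contains all states of height $\ge B_n/2\pi+C_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Recall that $\partial\Delta\subset\mathcal O$. The lower end of $\Theta_n$ is a nonzero periodic point outside $\mathcal O$, so it is outside $\overline\Delta$. The paths above then show that $\Delta_n\subset U_n^1$. The interior of $\Theta_n(S_n)$ joins $0$ to this point, so it meets every invariant curve of $\Delta$. Thus orbits in $\Delta\setminus\{0\}$ visit level $n$ in both time directions, which gives (1).

A visit at bounded height is within $O(3^{-n})$ of the critical orbit, whereas an invariant curve is compact in $\Delta$. This gives (2).

For (3), apply Yoccoz's lower bound for Siegel disks \cite{Y} to the branch of $f_n^{-1}$ on $D(0,|v|)$ which fixes $0$. The states of height $>B_n/2\pi+C_0-1$ have infinite $f_n$-orbits. Their lifts in the chart form a connected open set of points with bounded orbits, and it accumulates at $0$. So it lies in $\Delta$.
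\end{proof}

\subsection{Poincar\'e series and traps}

For $t\le\infty$ and $\z\in\Sigma$, set
\[\Xi_{n,t}(\z)=\sum_{0\le i\le t}\ \sum_{P^i(z)=\Theta_n(\z)}\frac{|\Theta_n'(\z)|^2}{|(P^i)'(z)|^2},\qquad\Gamma_n(t)=\Xi_{n,t}(\z_*),\qquad\Gamma_n=\Gamma_n(\infty)>0.\]
For $E\subset\Sigma$, a change of variables gives
\begin{equation}\label{count}
\int_E\Xi_{n,t}=\int_\C\#\{i\le t~;~P^i(z)\in\Theta_n(E)\}\,d\area(z).
\end{equation}
The integrand on the right vanishes outside a fixed disk. Define the \emph{collar}
\[\Col_n=\{\z\in\Sigma'~;~\im\z\ge-H,\ \Exp\z\notin U_n^1\}.\]
Every exit takes place in $\Theta_n(\Col_n)$. We write $Q_y$ for the \emph{band} of states with height in $[y,y+1]$. It has area $1$.

\begin{lemma}\label{trap}
There are an integer $s=s(H)$ and, for each $n\ge1$, a \emph{trap} $\Trap_n\subset U_n$ with the following properties.
\begin{enumerate}
\item No passage of $f_n$ meets $\Trap_n$. In particular, $\Trap_n\cap\Delta_n=\emptyset$.
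\item After a visit to $\Trap_n$, an orbit reaches level $n+s$ without meeting another trap on the way. This defines a bijection $\Trap_n\to Q_H$, up to null sets, with Jacobian $\asymp1$.
\item For all $t\le\infty$, we have $\Xi_{n,t}\asymp\Gamma_n(t)$ on $\Col_n$, and on the part of $S_n$ above $\Trap_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with the square $W_s=\{3\le\re\z\le4,\ H\le\im\z\le H+1\}$. Let $W_{i-1}$ be an integer translate of $\chi_{n+i-1}(W_i)$ contained in $\{3\le\re\z\le5\}$. On this strip, \eqref{contr} and $\im\chi_m(1)=0$ give
\[|\chi_m'|\le0.22,\qquad|\im\chi_m(\z)|\le1.03+0.22\,|\im\z| .\]
So if $s$ is large, $\Phi_n^{-1}(W_1)$ is a small set at a definite distance from $v$, with heights in $[-3/2,3/2]$. Over it, $f_n$ has two univalent inverse branches with values in a uniformly compact part of $U_n$. One of them differs from the translation by $-1$ in the petal. Let $\Trap_n$ be its image.

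Part (1) follows from (P) and lemma \ref{siegel}(1). After $\Trap_n$, the orbit runs along $\Pet_n$ from $\Phi_n^{-1}(W_1)$, then along $\Pet_{n+1}$ from $\Phi_{n+1}^{-1}(W_2)$, and so on. These runs avoid the traps, and at lower levels they consist of passages. The Jacobian is controlled by compactness. This proves (2).

For (3), apply Koebe's distortion theorem to each branch in $\Xi_{n,t}$, along a path of bounded length at a definite distance from $\Theta_n^{-1}(\mathcal O)$. We have already described such paths from $\Col_n$ to $\z_*$. From a point of $\Trap_n$, lift by $f_n$ the curve in the petal on which $\re\Phi_n$ is constant and $\im\Phi_n$ increases. By (P), a definite neighborhood of the lift avoids the critical orbit. The curve reaches height $2$ after a bounded length, and there its only preimage is in the petal. So the lift leaves $U_n^1$ before that. Its length is universally bounded, so it stays in $\Sigma'$ if $R_1$ is large, and it ends in $\Col_n$.
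\end{proof}

\subsection{The density of the Siegel disk}

A state of level $n$ with height $\ge3$ and lift $\z\in S_n$ is \emph{thick} if $F_n^{-1}(\z)\in S_n$, and \emph{thin} otherwise. By \eqref{near}, the thin states of $Q_y$ lie within $C(1/b_n+e^{-2\pi y})$ of the ray $i\sigma_n\R_+$. For sets of states $E$ and $X$ at two levels, let $E[X]$ be the set of points of $E$ which descend to $X$.

\begin{lemma}\label{equi}
Let $m<m'$ and $y,y^*\ge H$. Let $E$ be a set of states of level $m$ and height $\ge y$, which descend to each of the levels $m+1,\ldots,m'$ at heights $\ge y^*$. Let $E^+$ be its neighborhood of size $C/\min(b_m,e^{2\pi y})$, and let $\e=C/y^*+C/b_{m'}$. If $Q$ is a band of level $m'$ and $X\subset Q$, then
\begin{align*}
\area E[X]&\le(1+\e)\,\bigl(\area X+\area X^{\rm thin}\bigr)\,\area E^+[Q],\\
\area E^+[X]&\ge(1-\e)\,\area X^{\rm thick}\,\area E[Q].
\end{align*}
\end{lemma}

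\begin{proof}
Put $\theta=\Psi_m^{-1}\circ\Theta_{m'}$. As in \eqref{turn}, $f_m^r\circ\theta=\theta\circ F_{m'}$ for some integer $r$. For $0\le i<2r$, let $g_i=f_m^{2r-i}\circ\theta\circ F_{m'}^{-2}$, so that $g_{i+r}=g_i\circ F_{m'}^{-1}$. By (T), the states which descend to $\Exp\z$ are among the $g_i(\z)$. If $\Exp\z$ is thick, they are exactly those with $i<r$.

Suppose that $g_i(\z)$ is in $E$ and descends to $\Exp\z$. Then $g_i$ is a composition of the inverse branches of lemma \ref{heights}(2), each of which contracts by a factor $3$ at least. So on $D(\z,3)$ it takes values in $E^+$, and $|g_i'|$ varies by a factor at most $1+C/y^*$.

Let $\rho_E$ be the density of the push-forward, under descent, of area on $E$. Comparing term by term, for $x\in Q$ and thick $x'\in Q$ we get
\[\rho_E(x)\le(1+C/y^*)\,\rho_{E^+}(x'),\]
with an extra factor $2$ if $x$ is thin. Integrating over $X\times Q^{\rm thick}$ and over $Q\times X^{\rm thick}$ gives the two inequalities.
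\end{proof}

\begin{definition}
Given a starting level $n$, put $Y_n=H$. A level $m\ge n$ \emph{splits} if $\log b_m\ge2Y_m$. We then put $Y_{m+1}=e^{Y_m}$, and otherwise $Y_{m+1}=b_mY_m/2$. Let $k_n\le\infty$ be the number of levels which split.
\end{definition}

\begin{proposition}\label{lower}
Suppose that exactly $p$ levels in $\left[n,m\right[$ split. The states of $Q_H$ at level $n$ which descend to level $m$ at a height $\ge Y_m$ have area at least $c\,2^{-p}$. Moreover, $\area(\Delta_n\cap Q_H)\ge c\,2^{-k_n}$.
\end{proposition}

\begin{proof}
Consider a state $x$ of level $l$ with height $y\ge Y:=Y_l$. If $l$ does not split, $x$ descends at a height $\ge Y_{l+1}$ by \eqref{passive}. Suppose that $l$ splits and that $\re(-\sigma_l/x)\ge e^{-Y}|\sigma_l/x|$. Then $d\ge e^{2Y}$ and
\[u(x)\ge c\min(b_l,e^{2\pi y-Y})\ge c\,d^{5/6}.\]
By lemma \ref{heights}, $x$ again descends at a height $\ge Y_{l+1}$. This sector has area at least $\frac12-Ce^{-Y}$ in each band.

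Let $l_1<\dots<l_p$ be the levels which split. Call a state \emph{good} if it descends to level $m$ at a height $\ge Y_m$. Let $\delta_i$ be the infimum, over $y\ge Y_{l_i}$, of the area of the good thick states of $Q_y$ at level $l_i$. We have $\delta_p\ge1/3$. For $i<p$, let $E$ be the part of the above sector of $Q_y$ at distance more than $Ce^{-Y_{l_i}}$ from $\partial Q_y$ and from the thin states. Apply lemma \ref{equi} between $l_i$ and $l_{i+1}$, and sum over bands. We get
\[\delta_i\ge\tfrac12\bigl(1-C/Y_{l_i}\bigr)\,\delta_{i+1}.\]
Since $\sum1/Y_l\le2/H$, we obtain $\delta_1\ge c\,2^{-p}$. If $n<l_1$, apply the lemma once more, with $E$ the middle third of $Q_H$. This proves the first claim, which is immediate when $p=0$.

If $k_n<\infty$, take $m$ beyond the last level which splits. Then $B_m\le2Y_m\sum_{i\ge0}2^{-i}=4Y_m$. By lemma \ref{siegel}, the states of height $\ge Y_m$ and their preimages are in $\Delta_m$. So good states are in $\Delta_n$.
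\end{proof}

For $\a$ as in theorem \ref{t1}, we always take $H\ge\log(M+1)$. We call a level $m$ \emph{large} if $L\mid m+1$. Only large levels can split. Let $X_n$ be the set of $x\in\Delta_n$ such that the first visits of $\Psi_n(x)$ to the levels $n,n+1,\ldots$ all have height $\ge H$.

\begin{proposition}\label{upper}
For $\a$ as in theorem \ref{t1}, there is a $C'$ such that for all $n\ge jL$, the states of $X_n$ with height $\le H'$ have area at most $C'2^{-\log^*A_j}$.
\end{proposition}

\begin{proof}
By lemma \ref{siegel}(1), a state of $X_n$ descends to $X_m$ for every $m>n$. For $y\in H+\N$, set
\[\delta(y)=\sup\bigl\{\area(X_m\cap Q_y)+\area(X_m\cap Q_y)^{\rm thin}~;~m\ge jL\text{ large}\bigr\}\le2 .\]
Let $m\ge jL$ be large and assume $y\le\frac1{4\pi}\log A_j$. On $Q_y$,
\[u(x)=-\frac{b_m}{2\pi}\re\frac{\sigma_m}{x}+O(1),\qquad ce^{2\pi y}\le b_m\Bigl|\frac{\sigma_m}{x}\Bigr|\le Ce^{2\pi y}.\]
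From level $m+1$ to level $m+L$, heights increase and \eqref{passive} applies. So $X_m\cap Q_y$ descends to level $m+L$ at heights at most $\phi(y):=C''e^{2\pi y}$, with $C''=C''(M,L)$.

Let $E_1$ be the part of $X_m\cap Q_y$ which reaches level $m+1$ at a height $\ge4y+1$. Let $E_2$ be the rest, together with the thin part. By lemma \ref{heights}(2), $u\ge-Cy$ on $E_1$, and $|u|\le Cy$ on the thick part of $E_2$. Hence $\area E_1^+\le\frac12+C/y$ and $\area E_2^+\le C/y$. Lemma \ref{equi} yields
\begin{equation}\label{rec}
\delta(y)\le\Bigl(\frac12+\frac Cy\Bigr)\max_{4y\le y'\le\phi(y)}\delta(y')+\frac Cy\max_{y'\le\phi(y)}\delta(y').
\end{equation}

Let $\nu(y)$ be the least $i$ with $y\le\phi^{\circ i}(H)$. Let $p$ be the greatest $i$ with $\phi^{\circ i}(H)\le\frac1{4\pi}\log A_j$; we may assume $A_j$ large enough for it to exist. Since $7\phi(y)\le e^{7y}$ for large $y$, the difference $\log^*A_j-p$ is bounded above. Put
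\[w(y)=2^{\nu(y)-p}\,(1+y^{-1/2}).\]
If $\delta$ is replaced by $w$, the right side of \eqref{rec} is at most $2^{\nu(y)-p}\bigl(1+\frac12y^{-1/2}+8C/y\bigr)$. This is less than $w(y)$, because $H$ is large. We also have $\delta(y)\le w(y)$ when $\nu(y)>p$. If $\sup\delta/w$ exceeded $1$, it would be attained at one of the finitely many $y$ with $\nu(y)\le p$, contradicting \eqref{rec}. So $\delta\le w$.

Finally, the states of $X_n$ with height $\le H'$ reach the first large level $\ge n$ at a bounded height. One more application of lemma \ref{equi} concludes.
\end{proof}

\subsection{The proof}\label{proof}

We now prove proposition \ref{key}. Set $G_j(t)=\sum_{jL\le n<(j+1)L}\Gamma_n(t)$.

\medskip\noindent\textbf{Step 1. Many traps feed the same exit.}
Fix $j\ge1$ and $t\le\infty$. Choose $m$ with
\[(j+1)L+s\le m<(j+2)L\qquad\text{and}\qquad\Gamma_m(t)\le\frac{G_{j+1}(t)}{L-s}.\]
For $jL\le n<(j+1)L$, let $\Trap_n^*\subset\Trap_n$ correspond to the states of $Q_H$ at level $n+s$ which descend to level $m$ at a height $\ge H$. There is at most one large level in $\left[n+s,m\right[$. So $\area\Trap_n^*\gtrsim1$ by proposition \ref{lower}, independently of $L$.

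After a visit to some $\Trap_n^*$, an orbit reaches level $m$ in a state of $U_m$. By lemma \ref{trap}, it meets no trap of level $<m$ until it exits level $m$. So up to time $t$, the total number of its visits to the sets $\Trap_n^*$ is at most the number of its exits from level $m$, plus one if the last such visit is followed by no exit. Let $V$ be the set of points for which this extra term occurs. By \eqref{count} and lemma \ref{trap}(3),
\[G_j(t)\lesssim\Gamma_m(t)+\area V .\]
If $L$ is large enough in terms of $H$, that is, of $M$, we get
\begin{equation}\label{flux}
G_j(t)\le\tfrac12G_{j+1}(t)+C'\area V .
\end{equation}

\medskip\noindent\textbf{Step 2. The sequence $(\Gamma_n)$ is bounded.}
For finite $t$, $\sup_jG_j(t)$ is finite by \eqref{count} and lemma \ref{trap}(3). Since $V$ lies in a fixed disk, \eqref{flux} bounds it independently of $t$. Let $t\to\infty$.

\medskip\noindent\textbf{Step 3. Definition of $\beta_n$.}
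Suppose the orbit of $z$ enters $\Delta\setminus\{0\}$. Let $x_n(z)$ be the state of its first visit to level $n$ inside $\Delta$. By lemma \ref{siegel}(2), there is a least $\ell(z)\ge1$ such that $x_n(z)$ has height $\ge H$ for all $n\ge\ell(z)$. We set
\[\beta_n=\area\{z~;~\ell(z)\ge n\}.\]
We claim the following for almost every $z$.
\begin{itemize}
\item[($*$)] If the orbit of $z$ visits level $n$ in a state of $U_n\setminus X_n$ and never exits that level afterwards, then $\ell(z)>n$.
\end{itemize}
Indeed, the orbit is bounded and $\area(J_\a)=0$, so we may assume that it enters $\Delta\setminus\{0\}$. We use ($*$) only for visits which are outside $\Delta$ or are arrivals, and we restrict the claim to these. An arrival inside $\Delta$ is the visit $x_n(z)$, and then the claim is the definition of $X_n$. If the visit is outside $\Delta$, then $x_n(z)$ is the image under $f_n$ of a state outside $\Delta_n$. It also has a preimage in $\Delta_n$, so its height is less than $2$.

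\medskip\noindent\textbf{Step 4. Proof of (i).}
Take $t=\infty$ in step 1. A point of $V$ visits a trap $\Trap_n$ with $n\ge jL$ and never exits level $n$ afterwards. By ($*$), $\area V\le\beta_{jL}$. Iterating \eqref{flux} and using step 2, we get $G_j(\infty)\le2C'\beta_{jL}$ for all $j$. This gives (i).

\medskip\noindent\textbf{Step 5. Proof of (ii).}
Suppose $\ell(z)=n\ge2$. Then $x_n(z)\in X_n$, and its height is at most $H'$ by lemma \ref{heights}(5). This visit is an arrival, since the only preimage of $x_n(z)$ lies in $\Delta_n$.

Let $\mathcal H$ be the set of branches $h$ of $P^{-t}\circ\Theta_n$, $t\ge0$, which give an arrival at some state of height $\ge H$. They are univalent on $\Omega$ by lemma \ref{free}. Put $\z_0=R_0+iH$. Koebe's theorem and proposition \ref{upper} give
\[\area\{\ell=n\}\le C'\,2^{-\log^*A_{\lfloor n/L\rfloor}}\sum_{h\in\mathcal H}|h'(\z_0)|^2 .\]
Let $\mathcal H'\subset\mathcal H$ consist of the branches whose orbit does not end with a turn. They give an arrival at every thick state. If $h\in\mathcal H\setminus\mathcal H'$, then $h\circ F_n\in\mathcal H'$ by (T). So the sums over $\mathcal H$ and $\mathcal H'$ are comparable.

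For large $n$, proposition \ref{upper} shows that $Q_H^{\rm thick}\setminus X_n$ has area at least $1/2$. So the sum over $\mathcal H'$ is at most a constant times the integral, over $z$, of the number of arrivals in $Q_H\setminus X_n$. Each such arrival is either followed by an exit before the next arrival, or is as in ($*$). Therefore
\[\sum_{h\in\mathcal H}|h'(\z_0)|^2\lesssim\Gamma_n+\beta_n .\]
Summing over $n\ge jL$ proves (ii).\qed

\section{The divergent case}

We now show that orbits which converge to the post-critical set may have too many opportunities to fall into $\Delta$.

\begin{definition}
An interval of levels $[n,n']$ with $n<n'$ is a \emph{window} if $B_{n'}\le b_n\cdots b_{n'-1}$. A visit to level $m$ is \emph{exposed} if its height is at most $\frac1{2\pi}\log b_m+H$.
\end{definition}

\begin{proposition}\label{zero}
Let $\a$ be of high type. If there are disjoint windows $I_i$ with
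\[\sum_i\ \min_{m\in I_i}2^{-k_{m+s}}=\infty,\]
then $\area(J_\a)=0$.
\end{proposition}

\begin{proof}[Proof of theorem \ref{t1}(2) assuming proposition \ref{zero}]
The bound on $A_{j+1}$ gives $B_{(j+1)L}\le A_{j+1}+O(1)$. So $[jL,(j+1)L]$ is a window for large $j$.

Let $p=\log^*A_j$ and suppose that $\log^*A_{j+s+p+3}=p$ as well. Start the sequence $(Y_l)$ at $m+s$, with $m$ in this window. After $p$ splittings we have $Y_l\ge\T(p)$, so one of the first $p+1$ large levels does not split. If its entry is $A_i$, then $Y_l\ge A_i\ge\log A_{i+1}$ at the next large level, which does not split either. By induction no later level splits, and $k_{m+s}\le p$.

For each $p$, at most $p+s+3$ indices $j$ have been excluded. So $\sum2^{-\log^*A_j}$ still diverges over the remaining ones. Keeping either the even or the odd ones gives disjoint windows.
\end{proof}

We will use Lyubich's theorem \cite{L}: the orbit of almost every point of $J_\a$ converges to $\mathcal O$.

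\begin{lemma}\label{window}
Almost every $z\in J_\a$ visits every level. Moreover, for almost every $z\in J_\a$, every window $[n,n']$ with $n$ large enough contains a level $m<n'$ whose first visit by $z$ is exposed.
\end{lemma}

\begin{proof}
The critical orbit returns to level $m$ within a bounded time. So if the orbit of $z$ converges to $\mathcal O$, it accumulates at $0$ or at a point of $\Theta_m(\Sigma')$ above $\overline{U_m^0}$. In the second case it visits level $m$. In the first case it does so by \eqref{passive}, unless it hits $0$.

Let $y_m$ be the height of the first visit to level $m$, and suppose that none of these visits is exposed for $n\le m<n'$. Then the $y_m$ satisfy \eqref{passive}. Put $C_1=4C+C_0+1$, with $C$ as in \eqref{passive}. A state of level $n$ with height $\ge y_n+C_1$ descends to level $n'$ at a height at least
\[y_{n'}+(C_0+1)\,b_n\cdots b_{n'-1}\ge B_{n'}+C_0 .\]
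So it corresponds to a point of the Fatou set. By lemma \ref{free} and Koebe's theorem, the Fatou set has density $\gtrsim1$ in a disk centered at $z$, which some iterate maps to a set of diameter $O(3^{-n})$. Since $z\in J_\a$, the radius of this disk tends to $0$ as $n\to\infty$. At a Lebesgue density point of $J_\a$, this can happen for only finitely many $n$.
\end{proof}

\begin{lemma}\label{exposed}
The set of points whose first visit to level $m$ is exposed has area $\lesssim\Gamma_m+\Gamma_{m+1}$.
\end{lemma}

\begin{proof}
Let $V$ be the set of points whose orbit meets $\Theta_m(\Col_m)\cup\Theta_{m+1}(\Col_{m+1})$. Its area is $\lesssim\Gamma_m+\Gamma_{m+1}$.

Almost every point which visits one of these two levels at a height $\le-H/2$ belongs to $V$. Otherwise, by lemma \ref{heights}(4), its orbit returns forever at heights $<-H$. It is then bounded, avoids $\Delta$, and does not converge to $\mathcal O$. Such points form a null set.

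Let $z$ have its first visit to level $m$ at time $t$, exposed and of height $y>-H/2$. By the Hardy--Littlewood maximal inequality, it is enough to find a disk centered at $z$ in which $V$ has density $\gtrsim1$.

\emph{Case 1: $y>3H$.} Let $y'=\min(y,\frac1{2\pi}\log b_m-H)$, so that $H\le y-2H\le y'\le y$. On $Q_{y'}$, $|\sigma_m/x|$ is small, and $u(x)\le-ce^{2\pi y'}$ on a third of the band. By lemma \ref{heights}(3), this third leads to level $m+1$ at heights $\le-H$. Pull it back by lemma \ref{free} and use Koebe's theorem.

\emph{Case 2: $y\le3H$.} Let $\gamma:[0,1]\to S_m$ be the vertical segment from the position of the visit down to height $-H/2$. Let $z_\lambda$ be a lift of $\Theta_m\circ\gamma$ by $P^t$, with $z_0=z$. Call $\lambda$ \emph{covered} if the orbit of $z_\lambda$ up to time $t$ ends with two turns, both starting above $U_m^2$. This is an open condition. By (T), $0$ is not covered. Let $\lambda_1$ be the infimum of the covered parameters, or $1$ if there is none.

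Fix a small universal $\e$ and let $\lambda\le\lambda_1$, so that $\lambda$ is not covered. We claim that the pullback of $\Theta_m\bigl(D(\gamma(\lambda),2\e)\bigr)$ along the orbit of $z_\lambda$ has degree at most $4$. Each time it contains the critical point, the critical orbit follows it to a point of the disk above some $f_m^i(v)$. Different times give different $i$. Suppose $i\ge2$. The two preceding states lie in $U_m^0$. If $\e$ is small, the corresponding pullbacks of the disk by $F_m$ are proper and lie above $U_m^2$. Then $\lambda$ would be covered. So $i\le1$, which proves the claim.

If no parameter is covered, a disk of definite radius about $\gamma(1)$ lies in $\Col_m$. Otherwise, one of the last two turns of $z_{\lambda_1}$ starts above $\partial U_m^2$. The corresponding pullback of a disk of definite radius about $\gamma(\lambda_1)$ then lies in $\Col_m$. In both cases, the pullback of such a disk to $z_{\lambda_1}$ is contained in $V$. Cover $\gamma([0,\lambda_1])$ by a bounded number of overlapping disks of radius $\e$, and apply the distortion theorem for maps of bounded degree \cite[\S2]{CJY}. It follows that $V$ contains a disk about $z_{\lambda_1}$ of radius $\gtrsim|z-z_{\lambda_1}|$.
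\end{proof}

\begin{proof}[Proof of proposition \ref{zero}]
Consider the part of $\Trap_m$ which corresponds to $\Delta_{m+s}\cap Q_H$. By proposition \ref{lower}, it has area $\gtrsim2^{-k_{m+s}}$. An orbit which visits it never meets a trap again. So each orbit makes at most one such visit, all levels together. By \eqref{count} and lemma \ref{trap}(3),
\[\sum_m2^{-k_{m+s}}\,\Gamma_m<\infty .\]
If $\area(J_\a)>0$, lemmas \ref{window} and \ref{exposed} show that $\sum_{m\in I_i}\Gamma_m\gtrsim\area(J_\a)$ for all but finitely many $i$. This contradicts the hypothesis.
\end{proof}

\section{The optimal growth}

\begin{proof}[Proof of theorem \ref{t2}]
Put $x_j=\psi^{\circ j}(x_0)$.

\emph{Assume the series converges.} Take $M=N$ and $L$ as in theorem \ref{t1}. Let $a_n=N$ for $L\nmid n$. Define inductively
\[A_j=\max\Bigl(N,\Bigl\lfloor\tfrac12\sqrt{\psi(q_{jL-1})}\Bigr\rfloor\Bigr),\]
with $A_j=N$ as long as $q_{jL-1}<x_0$. This sequence is nondecreasing. For large $j$ and $q=q_{jL-1}$,
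\[\tfrac14q\sqrt{\psi(q)}\le q_{jL}\le\psi(q).\]
So $q_{n+1}\le\psi(q_n)$ for all large $n$. Applying the lower bound twice gives $q_{(j+1)L}\ge\psi(q_{(j-1)L})$. Since $A_j\ge q_{jL-1}/4$, there is a $j_0$ such that $A_j\ge x_{\lfloor j/2\rfloor-j_0}$ for large $j$. Theorem \ref{t1}(1) gives $\area(J_\a)>0$.

\emph{Assume the series diverges.} Let $\a$ be of high type with $q_{n+1}\le\psi(q_n)$ for large $n$. All the indices below are large. The product $\pi_n=b_0\cdots b_{n-1}$ lies between $q_n$ and $2q_n$. We have $b_n\le q_{n+1}$, hence
\[\log b_n\le\sqrt{\pi_n},\qquad B_n\le2\sqrt{\pi_n}.\]
So $[n,n']$ is a window as soon as $q_{n'}\ge q_n^4$. Let $n_j$ be the least $n$ with $q_n\ge x_j$. Then $q_{n_j}<x_{j+1}$, and $[n_j,n_{j+3}]$ is a window.

Start the sequence $(Y_l)$ at a level $n$. Suppose that $l'$ splits and that no level of $\left[l,l'\right[$ does. Since $b_i/2\ge b_i^{9/10}$,
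\[(\pi_{l'}/\pi_l)^{9/10}\le Y_{l'}\le\log b_{l'}\le\sqrt{\pi_{l'}} .\]
Thus $q_{l'}\le q_l^4$ and $q_{l'+1}\le\psi^{\circ3}(q_l)$. So if $l$ is the $i$-th level which splits,
\[\T(i-1)\le Y_l<b_l\le\psi^{\circ3i}(q_n).\]
For $m\in[n_j,n_{j+3}]$ we have $q_{m+s}\le x_{j+s+4}$. Hence $k_{m+s}\le p$ whenever $\log^*x_{j+s+3p+7}\le p$.

Among the $j$ with $\log^*x_j=p$, this condition excludes at most $s+3p+7$. So $\sum2^{-\log^*x_j}$ diverges over the remaining $j$, and hence over those in one residue class modulo $4$. The corresponding windows are disjoint, and proposition \ref{zero} gives $\area(J_\a)=0$.
\end{proof}

\appendix

\section{Perturbed Fatou coordinates and heights}

We prove lemma \ref{heights} and the claim about the ray. We drop the index $n$ and write $S=S_{n+1}$. Set
\[\tau(w)=\frac{\sigma}{1-e^{-2i\pi w/b}},\qquad\Lambda=\bigl\{R_2-|\im w|<\re w<b-R_2+|\im w|\bigr\}.\]
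The following facts are in \cite[\S1.5.3 and Appendix A]{BC}, for a universal $R_2$.
\begin{itemize}
\item We have $c\le b|\sigma|\le C$, because $f''(0)$ lies in a compact subset of $\C^*$.
\item The map $f$ lifts by $\tau$ to a map $\hat f$ commuting with translation by $b$. We have $|\hat f(w)-w-1|<1/4$ on $\Lambda$, and $\hat f(w)-w\to1$ as $\im w\to+\infty$.
\item There is a univalent map $\hat\Phi$ on $\Lambda$ with $\hat\Phi\circ\hat f=\hat\Phi+1$ and $\tau\circ\hat\Phi^{-1}=\Phi^{-1}$ on $\Sigma$. It is at bounded distance from a primitive of $1/(\hat f(w)-w)$. The difference $\hat\Phi(w)-w$ is bounded at $R_2+1$ and at $b-R_2-1$.
\end{itemize}
By Schwarz's lemma in the variable $\tau(w)$, we have $|\hat f(w)-w-1|\le C|\tau(w)|$. Put $\rho=\min(|w|,|w-b|)$. On $\Lambda$, $|\tau(w)|$ is comparable to $1/\rho$ if $|\im w|\le b$, to $e^{-2\pi\im w/b}/b$ if $\im w\ge b$, and to $1/b$ if $\im w\le-b$. Integrate from the nearer base point, first vertically and then horizontally. This gives
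\begin{equation}\label{fatou}
|\hat\Phi(w)-w|\le C\log\bigl(2+\min(\rho,b)\bigr)+\frac Cb\max(0,-\im w).
\end{equation}

\emph{The ray.} We have $\tau(w)\in i\sigma\R_+$ exactly when $e^{-2i\pi w/b}\in1+i\R_+$. Then $\im w>0$ and, modulo $b$,
\[-b/4<\re w\le-c\min(b,|w|).\]
By \eqref{fatou}, no such point lies in $\hat\Phi^{-1}(\Sigma)$, provided $R_0-2R_1$ and then $N$ are large.

\begin{proof}[Proof of lemma \ref{heights}]
Let $\gamma$ be the preimage under $\hat\Phi$ of the right side of $S$. The region $\mathcal F$ between $\gamma$, excluded, and $\gamma+b$, included, is a fundamental domain for $\tau$. By \eqref{fatou}, if $w\in\mathcal F$ and $\rho$ is large, then $D(w,c\rho)\subset\Lambda$. Near such a point, $c\le|\hat\Phi'|\le C$ and $|\hat\Phi''|\le C/\rho$.

A state $x$ of height $y\ge H$ has a lift $w\in\mathcal F$ with $\rho$ large, $\min(\rho,b)\le Cd$ and $\im w=u(x)$. So $\eta=\im\hat\Phi(w)$ satisfies
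\begin{equation}\label{eta}
|\eta-u(x)|\le C\log d+\frac Cb\max(0,-u(x)).
\end{equation}
If $|\eta|\ge H-1$, then \eqref{fatou} shows that $\rho\ge c|\eta|$ on the curve $\{\im\hat\Phi=\eta\}\cap\mathcal F$. So an $\hat f$-orbit on this curve stays in $\Lambda$ all the way from $\hat\Phi^{-1}(S)$ to $\hat\Phi^{-1}(S)+b$.

Suppose $\eta<0$, and let $w'$ be the last point of that orbit. Apply \eqref{fatou} at $w'$ and at $w'-b$. The visit to level $n+1$ has height $\eta+O(\log|\eta|+|\eta|/b)\le3\eta/4$. This gives (4) and, with \eqref{eta}, it gives (3).

Suppose $\eta>0$. The orbit projects to the passage associated with the state $\Exp\hat\Phi(w)$. Every passage which ends at a height $\ge H$ arises in this way. Along it $|\tau|\le C/\eta$, which gives (5). The state $x$ descends to $f_{n+1}(\Exp\hat\Phi(w))$, whose height is within $1$ of $\eta$. With \eqref{eta}, this gives (1) and the first claim of (2). The inverse branch is
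\[g=\Exp^{-1}\circ\,\tau\circ\hat\Phi^{-1}\circ(F_{n+1}^{-1}+i)\]
for some integer $i$. Since $\tau'=\mathrm{const}\cdot\tau(\tau-\sigma)$, with a constant of modulus $2\pi/(b|\sigma|)$, we get $|g'|\le C(|x|+|\sigma|)\le C/d$ and $|g''/g'|\le C/\eta$ on a disk of radius $3$.
\end{proof}

\end{document}
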